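\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\RR}{{\mathbb R}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\bB}{{\mathbf B}}
\newcommand{\bA}{{\mathbf A}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cov}{{\rm cov}}
\newcommand{\vol}{{\rm vol}}

\begin{document}

\title[Nonlinear frames and discretization]{Nonlinear frames at finite precision and an improvement of Bourgain's discretization theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A nonlinear frame is a bi-Lipschitz map between Banach spaces. We study how accurately its frame inequalities must hold on the unit ball of an $n$-dimensional space in order that a linear frame with comparable bounds exist. By Bourgain's discretization theorem of 1987, accuracy $\exp(-(n/\epsilon)^{Cn})$ suffices to recover the bounds up to a factor $1-\epsilon$. Giladi, Naor and Schechtman conjectured that this estimate can be improved. We confirm their conjecture by showing that accuracy $\exp(-(2/\epsilon)^{Cn})$ suffices, with no assumption on the geometry of either space. If a factor $\Gamma\in[2,n]$ may be lost, then $\exp(-\exp(Cn\Gamma^{-1/100}))$ suffices, so the top exponent is $o(n)$ as soon as the loss is unbounded.

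Both estimates come from a theorem on submartingales of norms, which is proved by testing the norms against an adaptively chosen sequence of Gaussian measures. They have versions for maps that are stable only in sparse directions.
\end{abstract}

\maketitle

\section{Introduction}

Let $\bB_1$ and $\bB_2$ be real Banach spaces, both norms being written as $\|\cdot\|$. Following Sun and Tang \cite{suntang}, we regard a map $F:\bB_1\to\bB_2$ as a {\em nonlinear frame} if, after rescaling,
\begin{equation}\label{frame.def}
A\|x-y\|\le \|F(x)-F(y)\|\le \|x-y\|\quad {\rm for\ all}\ x,y\in\bB_1,
\end{equation}
where $0<A\le 1$. The linear examples are the analysis operators of Hilbert and Banach frames \cite{chl99}. The reconstruction algorithms in \cite{suntang} are driven by such a linear operator, which is assumed to be given along with $F$.

Suppose from now on that $\bB_1$ has finite dimension $n$, and let $K$ be its closed unit ball. Then a differentiation argument turns \eqref{frame.def} into a linear frame with almost the same bounds \cite{hm82}. That argument uses \eqref{frame.def} at arbitrarily small distances, which noisy or quantized measurements do not resolve. We say that $F$ is a {\em nonlinear frame at precision $\delta$} if
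\begin{equation}\label{precision.def}
A\|x-y\|-\delta\le \|F(x)-F(y)\|\le \|x-y\|+\delta\quad {\rm for\ all}\ x,y\in K.
\end{equation}
Such a map may be piecewise constant.

\smallskip
\noindent{\bf Question 1}: {\em For which $\delta$ does \eqref{precision.def} guarantee a linear frame from $\bB_1$ to $\bB_2$ with almost the same bounds?}
\smallskip

This is Bourgain's discretization problem, the quantitative form of Ribe's rigidity theorem \cite{ribe76}; see \cite{naor12} for its place in the Ribe program. It is usually stated for nets. A {\em $\delta$-net} of $K$ is a maximal $\delta$-separated subset. For $Z\subset \bB_1$, let $c_{\bB_2}(Z)$ be the infimum of the distortions of bi-Lipschitz embeddings of $Z$ into $\bB_2$. The {\em discretization modulus} $\delta_{\bB_1\hookrightarrow\bB_2}(\epsilon)$ is the supremum of those $\delta\in(0,1)$ for which every $\delta$-net $Z$ of $K$ satisfies $c_{\bB_2}(Z)\ge(1-\epsilon)c_{\bB_2}(\bB_1)$. Bourgain's theorem \cite{bourgain87}, in the form given by Giladi, Naor and Schechtman \cite{gns12}, states that
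\begin{equation}\label{bourgain.bound}
\delta_{\bB_1\hookrightarrow\bB_2}(\epsilon)\ge \exp\big(-(c_{\bB_2}(\bB_1)/\epsilon)^{Cn}\big)\ge \exp\big(-(n/\epsilon)^{Cn}\big),\quad 0<\epsilon<1,
\end{equation}
whenever $\bB_2$ is infinite-dimensional. Here and below $C$ is an absolute constant, which may change between occurrences.

Other proofs, with estimates of the same order, were found for uniformly convex targets in \cite{hln16,hn19,linaor13}. Polynomial estimates hold for special targets such as $L_p$, see \cite{gns12,or18}. In \cite[Section 1]{gns12} it is conjectured that the general estimate can be improved. As far as we know, no improvement for general targets has appeared. In Theorem \ref{linear.thm} and Corollary \ref{modulus.cor} of Section \ref{linear.section}, we prove that
\begin{equation}\label{first.bound}
\delta_{\bB_1\hookrightarrow\bB_2}(\epsilon)\ge \exp\big(-(2/\epsilon)^{Cn}\big).
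\end{equation}
Thus neither the dimension nor the distortion is needed in the base.

Bourgain's argument checks a candidate operator on a fixed net of directions, and it spends at least one scale for each direction in that net. It therefore uses exponentially many scales, however weak a conclusion one asks for.

\smallskip
\noindent{\bf Question 2}: {\em Are subexponentially many scales enough if the linear frame may have worse bounds than $F$?}
\smallskip

The answer is affirmative. We show, also in Corollary \ref{modulus.cor}, that every $\delta$-net $Z$ of $K$ satisfies
\begin{equation}\label{second.bound}
c_{\bB_2}(\bB_1)\le \Gamma\, c_{\bB_2}(Z)\quad {\rm if}\quad \delta\le \exp\big(-\exp(Cn\Gamma^{-1/100})\big),\ \ 2\le\Gamma\le n.
\end{equation}
For instance, a loss of $n^\alpha$ with $0<\alpha<1/2$ lowers the top exponent from order $n\log n$ to order $n^{1-\alpha/100}$. Theorem \ref{linear.thm} also applies when the lower bound in \eqref{precision.def} is known only for differences $x-y$ in a union of subspaces, the model for sparse signals in \cite{suntang}.

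As in \cite{bourgain87}, the linear frame is a derivative of a smoothed copy of $F$. The derivatives at successive scales form a martingale of operators $T_t$, and so $v\mapsto\|T_tv\|$ is a submartingale of seminorms. In each fixed direction such a process soon settles down. What has to be controlled is its relative change in all directions at once.

\smallskip
\noindent{\bf Question 3}: {\em For how many steps can a bounded submartingale of norms keep falling, in some direction, well below its conditional mean?}
\smallskip

Theorem \ref{submartingale.thm} bounds this number, and the bound depends only quasi-polynomially on the ratio between the largest and the smallest admissible norm. In Section \ref{submartingale.section} we observe that, by shortening the process by a factor $e^{Cp}$, one can make its norms agree outside a set of measure $e^{-p}$, for any one prescribed probability measure. In Section \ref{gaussian.section} we choose these measures to be Gaussians which grow until they fill out the unit balls of the norms. Enlarging the covariance by a factor $1+s$ on an $m$-dimensional subspace requires $p$ of order $s^2n$, while it increases the logarithm of the volume by about $sm$. Many small steps are therefore much cheaper than a single large one. The subspaces are supplied by Pisier's regular version \cite{pisier89} of Milman's ellipsoids \cite{milman86}, and each step is justified by a gradient estimate proved in Appendix \ref{gradient.appendix}.

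The estimates \eqref{first.bound} and \eqref{second.bound} are still doubly exponential. Appendix \ref{example.appendix} shows that the leading terms in Theorem \ref{submartingale.thm} cannot be reduced, except for constant factors and the exponent $1/100$, which we have not optimized. That example concerns submartingales only; we make no claim here about optimality of the modulus itself.

\section{Linearization of nonlinear frames}\label{linear.section}

In this section we construct linear frames from nonlinear frames at finite precision, and we deduce \eqref{first.bound} and \eqref{second.bound}.

\begin{thm}\label{linear.thm}
Let $\bB_1$ be an $n$-dimensional Banach space with unit ball $K$, let $\bA$ be a union of linear subspaces of $\bB_1$, and let $\bB_2$ be a Banach space. Assume that $0<A\le1$, $0<\delta<1/e$, and that $F:K\to\bB_2$ satisfies
\begin{align}
\|F(x)-F(y)\|&\le \|x-y\|+\delta && {\rm for\ all}\ x,y\in K,\label{upper.eq}\\
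\|F(x)-F(y)\|&\ge A\|x-y\|-\delta && {\rm for\ all}\ x,y\in K\ {\rm with}\ x-y\in\bA.\label{lower.eq}
\end{align}
Then the following statements hold.
\begin{itemize}
\item[{(i)}] If $0<\epsilon<1$ and
$$\log\log\frac1\delta\ge Cn\log\frac2\epsilon+C\log^8\frac{2n}{\epsilon A},$$
then there is a linear operator $T:\bB_1\to\bB_2$ with $\|T\|\le1$ and $\|Tv\|\ge(1-\epsilon)A\|v\|$ for all $v\in\bA$.
\item[{(ii)}] If $2\le\Gamma\le n$ and
$$\log\log\frac1\delta\ge Cn\Gamma^{-1/100}+C\log^8\frac{2n}{A},$$
then there is a linear operator $T:\bB_1\to\bB_2$ with $\|T\|\le1$ and $\|Tv\|\ge A\|v\|/\Gamma$ for all $v\in\bA$.
\end{itemize}
\end{thm}

The proof rests on a result about random norms. Let $|\cdot|$ be the Euclidean norm on $\RR^n$. For $Q\ge\max(n,2)$, let $\cM$ be the set of all norms $N$ on $\RR^n$ with
\begin{equation}\label{class.def}
|v|\le N(v)\le Q|v|,\quad v\in\RR^n,
\end{equation}
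equipped with the topology of uniform convergence on the unit sphere. Let $U_0,\ldots,U_{L-1}$ be independent random vectors, and write $\EE_t$ for the expectation with $U_0,\ldots,U_{t-1}$ held fixed. We call $N_0,\ldots,N_L$ a {\em submartingale of norms of length $L$} if each $N_t$ is an $\cM$-valued Borel function of $U_0,\ldots,U_{t-1}$ and
$$N_t(v)\le \EE_tN_{t+1}(v)\quad {\rm for\ all}\ v\in\RR^n\ {\rm and}\ 0\le t<L.$$
Inequalities involving $\EE_t$ are required for all values of the fixed variables.

\begin{thm}\label{submartingale.thm}
Let $N_0,\ldots,N_L$ be a submartingale of norms, and let $\omega:\RR^n\to[0,\infty)$ satisfy
\begin{equation}\label{omega.eq}
\omega(v)\le\EE_tN_{t+1}(v)\quad {\rm for\ all}\ v\in\RR^n\ {\rm and}\ 0\le t<L.
\end{equation}
\begin{itemize}
\item[{(i)}] If $1/Q\le\epsilon<1$ and $\log L\ge Cn\log(2/\epsilon)+C\log^8Q$, then one of $N_1,\ldots,N_L$ takes a value $N^*$ with $\omega\le(1+\epsilon)N^*$ on $\RR^n$.
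\item[{(ii)}] If $2\le\Gamma\le n$ and $\log L\ge Cn\Gamma^{-1/100}+C\log^8Q$, then one of $N_1,\ldots,N_L$ takes a value $N^*$ with $\omega\le\Gamma N^*$ on $\RR^n$.
\end{itemize}
\end{thm}

Theorem \ref{submartingale.thm} is proved in the next two sections. The reduction to it is a martingale form of the smoothing argument in \cite{bourgain87,gns12}, and the estimate along chords is of the kind used in \cite{gns12,jms09}. We need Begun's lemma \cite{begun99}, as stated in \cite{gns12}: if $W\subset\bB_1$ is convex and $f:W+\tau K\to\bB_2$ satisfies $\|f(x)-f(y)\|\le\|x-y\|+\eta$, then the average of $f$ over $x+\tau K$ is a $(1+n\eta/(2\tau))$-Lipschitz function of $x\in W$.

\begin{proof}[Proof of Theorem \ref{linear.thm}]
Take $0<\epsilon<1$ and an integer $L\ge1$. Set $\lambda=\epsilon A/(10n)$ and $\rho_t=\lambda^{t+1}$ for $0\le t\le L$, and assume that
\begin{equation}\label{delta.condition}
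\sqrt\delta\le\rho_L.
\end{equation}
Split $K$ into finitely many Borel sets of diameter at most $\delta$, and on each of them replace $F$ by its value at one point of the set. The resulting map has finite range and satisfies \eqref{upper.eq} with $3\delta$ in place of $\delta$. For $x\in K/2$, let $G(x)$ be its average over $x+\sqrt\delta K$. By Begun's lemma and \eqref{delta.condition}, the map $G$ is $(1+\epsilon)$-Lipschitz. By \eqref{upper.eq},
$$\|G(x)-F(x)\|\le\sqrt\delta+2\delta\le3\rho_L.$$

Let $U_0,\ldots,U_L$ be independent and uniformly distributed in $K$. Since $\sum_t\rho_t\le1/9$, we may define
$$G_t(x)=\EE\, G\Big(x+\sum_{j=t}^L\rho_jU_j\Big),\quad \|x\|<1/4,\ \ 0\le t\le L.$$
Each $G_t$ is the convolution of a density with a Lipschitz map into a finite-dimensional space. Hence it is continuously differentiable, and
\begin{equation}\label{Gt.estimate}
\|G_t'(x)\|\le1+\epsilon\quad{\rm and}\quad\|G_t(x)-F(x)\|\le6\rho_t.
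\end{equation}
Put $x_t=\sum_{j<t}\rho_jU_j$ and $T_t=G_t'(x_t)$. Differentiating the identity $G_t(x)=\EE\,G_{t+1}(x+\rho_tU_t)$ at $x_t$ gives $T_t=\EE_tT_{t+1}$ for $t<L$.

Let $v\in\bA$ be a unit vector, and let $I$ be a chord of the ball $x_t+\rho_tK$ parallel to $v$, of length $\ell$. Applying \eqref{lower.eq} and \eqref{Gt.estimate} at its endpoints, we get
\begin{equation}\label{chord.eq}
\int_I\|G_{t+1}'(x)v\|\,dx\ge A\ell-\delta-12\rho_{t+1}\ge A\ell-13\rho_{t+1}.
\end{equation}
The chords are indexed by the points $y$ of the projection of $K$ along $v$. Their length is a concave function of $y$, equal to $2\rho_t$ at $y=0$. So it is at least $2\rho_t(1-\|y\|)$, where $\|y\|$ is the quotient norm, and its mean over $y$ is at least $2\rho_t/n$. Integrating \eqref{chord.eq} over $y$ therefore yields
\begin{equation}\label{mean.lower}
\EE_t\|T_{t+1}v\|\ge A-\frac{13n\rho_{t+1}}{2\rho_t}\ge(1-\epsilon)A.
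\end{equation}

By John's theorem we may identify $\bB_1$ with $\RR^n$ so that $|v|\le\epsilon A\|v\|\le\sqrt n|v|$. Then
$$N_t(v):=\|T_tv\|+\epsilon A\|v\|,\quad 0\le t\le L,$$
is a submartingale of norms with $Q=3n/(\epsilon A)$. By \eqref{mean.lower}, it satisfies \eqref{omega.eq} for the function $\omega$ equal to $A\|v\|$ on $\bA$ and to zero elsewhere. If it takes a value $N^*$ with $\omega\le\theta N^*$, then the corresponding operator $T_t$, divided by $1+\epsilon$, is an operator $T$ with
\begin{equation}\label{T.estimate}
\|T\|\le1\quad{\rm and}\quad\|Tv\|\ge\frac{\theta^{-1}-\epsilon}{1+\epsilon}A\|v\|,\quad v\in\bA.
\end{equation}

Let $L$ be the least integer allowed in Theorem \ref{submartingale.thm}(i), and let $\theta=1+\epsilon$. The fraction in \eqref{T.estimate} is then at least $1-3\epsilon$. Condition \eqref{delta.condition} reads
$$\log\log(1/\delta)\ge\log(2L+2)+\log\log(1/\lambda).$$
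Replacing $\epsilon$ by $\epsilon/3$ proves (i).

For $\Gamma<8$, statement (ii) follows from (i) with $\epsilon=1/2$. For $\Gamma\ge8$, take $\epsilon=2/\Gamma$ and use Theorem \ref{submartingale.thm}(ii) with $\theta=\Gamma/4$ in place of $\Gamma$. The fraction in \eqref{T.estimate} is then at least $1/\Gamma$, and $Q\le2n^2/A$. This proves (ii).
\end{proof}

The choice $\bA=\bB_1$ gives the estimates for nets.

\begin{cor}\label{modulus.cor}
Let $\bB_1$ and $\bB_2$ be Banach spaces with $\dim\bB_1=n$ and $\dim\bB_2=\infty$. Then \eqref{first.bound} holds for all $0<\epsilon<1$, and \eqref{second.bound} holds for every $\delta$-net $Z$ of the unit ball of $\bB_1$.
\end{cor}

\begin{proof}
John's theorem gives $c_{\bB_2}(\bB_1)\le n$, so it suffices to consider $\delta$-nets $Z$ with $c_{\bB_2}(Z)<n$. Let $c_{\bB_2}(Z)<1/A<n$, and choose a map on $Z$ with the bounds in \eqref{frame.def}. Composing it with a nearest-point map from $K$ to $Z$, we get a nonlinear frame at precision $2\delta$. We apply Theorem \ref{linear.thm} and let $1/A$ decrease to $c_{\bB_2}(Z)$.

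As $\log^8(2n/A)\le Cn^{99/100}\le Cn\Gamma^{-1/100}$, part (ii) gives \eqref{second.bound}. For $\epsilon\ge1/n$ we have $\log^8(2n/(\epsilon A))\le Cn$, and part (i) gives \eqref{first.bound}. For $\epsilon<1/n$ we have $n/\epsilon\le\epsilon^{-2}$, and \eqref{first.bound} is contained in \eqref{bourgain.bound}.
\end{proof}

\section{Submartingales of norms}\label{submartingale.section}

In this section we derive Theorem \ref{submartingale.thm} from a deterministic statement on families of norms. Fix a sufficiently large absolute constant $h_0$. Enlarging $Q$ only enlarges $\cM$. So we assume from now on that $Q\ge\max(n,Q_0)$, where the absolute constant $Q_0$ is sufficiently large in terms of $h_0$.

A {\em test} is a pair $(\nu,p)$, where $\nu$ is a Borel probability measure on $\RR^n\setminus\{0\}$ and $p\ge4\log Q$. The number $p$ is its {\em cost}. A family $\cN\subset\cM$ {\em passes} the test if
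\begin{equation}\label{test.def}
\nu\big\{v:\ |N(v)-\tilde N(v)|>e^{-p}N(v)\big\}\le e^{-p}\quad{\rm for\ all}\ N,\tilde N\in\cN.
\end{equation}
A {\em testing rule} starts from $\cN_0=\cM$. Having seen $\cN_0\supset\cdots\supset\cN_{j-1}$, it either stops or selects a test $(\nu_j,p_j)$. In the second case it is handed an arbitrary nonempty family $\cN_j\subset\cN_{j-1}$ that passes this test.

\begin{thm}\label{rule.thm}
Let $h_0\le h_*\le h_0n^{1/100}$. There is a testing rule which, whatever families it is handed, stops after at most $Q$ tests of total cost at most $C(n/h_*+\log^8Q)$, and whose last family $\cN$ satisfies
\begin{equation}\label{equivalent.eq}
\tilde N\le h_*^{67}N\quad{\rm on}\ \RR^n\quad{\rm for\ all}\ N,\tilde N\in\cN.
\end{equation}
\end{thm}

We prove Theorem \ref{rule.thm} in Section \ref{gaussian.section}. The families handed to the rule will come from pieces of the submartingale. A {\em window} of length $\ell$ is a process $N_s,\ldots,N_{s+\ell}$ obtained by fixing the values of $U_0,\ldots,U_{s-1}$. After relabeling it is again a submartingale of norms, and it inherits \eqref{omega.eq}. The {\em defect} of a submartingale of length $L$ with respect to a closed family $\cN\subset\cM$ is
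$$\frac1L\sum_{t=1}^L\PP(N_t\notin\cN).$$

\begin{prop}\label{window.prop}
Let $(\nu,p)$ be a test and let $M\ge e^{8p}$ be an integer. Assume that a submartingale of norms of length $M\ell$ has defect $\beta$ with respect to a closed family $\cN$. Then some window of length $\ell$ has defect at most $\beta+e^{-p}$ with respect to some closed family $\cN'\subset\cN$ that passes the test.
\end{prop}

\begin{proof}
For $s\in\{0,\ell,\ldots,(M-1)\ell\}$ and $1\le t\le\ell$, the submartingale property gives $\EE[N_s(v)(N_{s+t}(v)-N_s(v))]\ge0$. Hence
$$\EE(N_{s+t}(v)-N_s(v))^2\le\EE N_{s+t}(v)^2-\EE N_s(v)^2\le\EE N_{s+\ell}(v)^2-\EE N_s(v)^2.$$
The sum of the right-hand side over $s$ is at most $Q^2|v|^2$. Define
$$d(N,\tilde N)=\int\frac{|N(v)-\tilde N(v)|}{|v|}\,d\nu(v).$$
By the Cauchy--Schwarz inequality, the average of $\EE\,d(N_{s+t},N_s)$ over $s$ and $t$ is at most $Q/\sqrt M$. Set
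$$\cN(s)=\big\{N\in\cN:\ d(N,N_s)\le e^{-2p}/2\big\}.$$
By Markov's inequality, the average of $\PP(N_{s+t}\notin\cN(s))$ over $s$ and $t$ is at most $\beta+2e^{2p}Q/\sqrt M\le\beta+e^{-p}$. So we can fix $s$ and the values of $U_0,\ldots,U_{s-1}$ in such a way that the window has defect at most $\beta+e^{-p}$ with respect to $\cN'=\cN(s)$. Any two members of $\cN'$ satisfy $d(N,\tilde N)\le e^{-2p}$. Since $N(v)\ge|v|$, Markov's inequality gives \eqref{test.def}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{submartingale.thm}]
Suppose that a testing rule makes at most $Q+1$ tests, of total cost at most $P$, and always ends with a family in which $\tilde N\le\theta N$ for all members $N,\tilde N$. We claim that if $L\ge2^{\lceil13P\rceil}$, then one of $N_1,\ldots,N_L$ takes a value $N^*$ with
\begin{equation}\label{claim.eq}
\omega\le\Big(\theta+\frac1{2Q}\Big)N^*.
\end{equation}
Truncate the process to length $2^{\lceil13P\rceil}$, and answer the $j$th test by Proposition \ref{window.prop} with $M=2^{\lceil12p_j\rceil}$. The length suffices for all these divisions. The defect starts at zero and never exceeds $(Q+1)Q^{-4}\le1/(2Q^2)$, so all the families are nonempty. Let $N_0,\ldots,N_\ell$ be the last window and $\cN$ the last family. Let $N^*\in\cN$ be a value taken by one of $N_1,\ldots,N_\ell$. By \eqref{class.def} and \eqref{omega.eq},
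$$\omega(v)\le\frac1\ell\sum_{t=1}^\ell\EE N_t(v)\le\theta N^*(v)+\frac{Q|v|}{2Q^2},$$
which proves \eqref{claim.eq}.

To prove (i), run the rule of Theorem \ref{rule.thm} with $h_*=h_0$, and put $\Gamma_0=h_0^{67}$ and $\eta=\epsilon/(8\Gamma_0^2)$. Fix a norm in the resulting family. Let $V$ be an $\eta$-net of its unit sphere with respect to that norm, so that $\#V\le(3/\eta)^n$. We add one more test, with $\nu$ uniform on $V$ and
$$p=(n+1)\log(3/\eta)+4\log Q.$$
Since $e^{-p}<1/\#V$ and $e^{-p}\le\eta$, members of the next family satisfy $\tilde N\le(1+\eta)N$ at every point of $V$. A point $u$ of the sphere has $N(u)\ge1/\Gamma_0$, and approximating it from $V$ gives
$$\tilde N(u)\le(1+\eta)(N(u)+\Gamma_0\eta)+\Gamma_0\eta\le(1+\epsilon/2)N(u).$$
Now (i) follows from \eqref{claim.eq} with $\theta=1+\epsilon/2$.

If $\Gamma<h_0^{100}$, then (ii) follows from (i) with $\epsilon=1/2$. Otherwise we use Theorem \ref{rule.thm} with $h_*=\Gamma^{1/100}$, and (ii) follows from \eqref{claim.eq} because $h_*^{67}+1\le\Gamma$.
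\end{proof}

\section{Gaussian tests for families of norms}\label{gaussian.section}

In this section we construct the testing rule of Theorem \ref{rule.thm}.

We begin with notation. Let $B_N$ be the closed unit ball of a norm $N$, and let $H(\cN)$ be the closed convex hull of $\bigcup_{N\in\cN}B_N$. For a nonempty family $\cN\subset\cM$, this is a symmetric convex body inside the Euclidean unit ball, and it shrinks with $\cN$. Let $\cov(W_1,W_2)$ be the least number of translates of $W_2$ that cover $W_1$. For a positive definite matrix $\Sigma$, let $\gamma_\Sigma$ be the centered Gaussian measure with covariance $\Sigma$, and put
$$|x|_\Sigma=|\Sigma^{-1/2}x|,\qquad\cE_\Sigma=\{x:\ |x|_\Sigma\le\sqrt n\},\qquad\Sigma_0=(nQ^4)^{-1}I.$$
We say that $(\cN,\Sigma)$ has {\em type $(a,b,R)$} if
\begin{equation}\label{type.def}
\gamma_\Sigma(B_N)\ge e^{-a}\ \ {\rm for\ all}\ N\in\cN\quad{\rm and}\quad\cov(H(\cN),R\cE_\Sigma)\le e^b.
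\end{equation}

Two classical results will be used. The first is Pisier's theorem \cite{pisier89}, see also \cite[Chapter 7]{pisierbook}: there is an absolute constant $C_0$ such that every symmetric convex body $H\subset\RR^n$ admits a centered ellipsoid $\cD$ with
\begin{equation}\label{pisier.eq}
\max\big(\cov(H,t\cD),\ \cov(\cD,tH)\big)\le e^{C_0n/t}\quad{\rm for\ all}\ t\ge1.
\end{equation}
The second is Anderson's inequality \cite{anderson55}: a centered Gaussian measure gives a symmetric convex set at least as much mass as any translate of that set.

We also need two estimates for a Borel set $X\subset\RR^n$. For any $z\in\RR^n$,
\begin{equation}\label{shift.eq}
\gamma_\Sigma(X-z)\le e^{|z|_\Sigma^2/2}\gamma_\Sigma(X)^{1/2}.
\end{equation}
If the eigenvalues $\lambda_i$ of $\Sigma^{-1}\tilde\Sigma$ satisfy $|\lambda_i-1|\le s\le1/2$, then
\begin{equation}\label{tilt.eq}
\gamma_{\tilde\Sigma}(X)\le e^{s^2n/2}\gamma_\Sigma(X)^{1/2}.
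\end{equation}
Both follow from the Cauchy--Schwarz inequality, since the squares of the relevant densities have $\gamma_\Sigma$-integrals $e^{|z|_\Sigma^2}$ and $\prod_i(1-(\lambda_i-1)^2)^{-1/2}\le e^{s^2n}$, respectively.

The rule consists of stages, each of which lowers the radius $R$ in \eqref{type.def} from $e^h$ to a power of $h$.

\begin{prop}\label{stage.prop}
Let $h\ge h_0$ and $h^{20}\le Q$. Assume that $(\cN,\Sigma)$ has type $(n/h^8,b,e^h)$, where $b\le n$ and $\Sigma\succeq\Sigma_0/2$. Then at most $17h^7$ adaptively chosen tests, each of cost
\begin{equation}\label{cost.eq}
p=40(n/h^8+\log Q),
\end{equation}
lead to a family $\cN'\subset\cN$ and a matrix $\Sigma'\succeq(1-34/h^2)\Sigma$ such that $(\cN',\Sigma')$ has type $(2n/h^8,\ b+2n/h,\ h^{65})$.
\end{prop}

For its proof we need to know that, after a Gaussian test, most gradients of any one norm are small on the unit balls of all the others simultaneously.

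\begin{prop}\label{gradient.prop}
Let $S\succeq\Sigma_0/4$ and $p\ge5\log Q$, and let $\cN$ pass the test $(\gamma_S,p)$. Given $N\in\cN$ and an integer $k\ge1$, let $X_N$ be the set of all $v$ such that either $N$ is not differentiable at $v$, or
$$N(v)\le2Q\quad{\rm and}\quad\max_{x\in H(\cN)}\langle\nabla N(v),x\rangle>\frac{6(n+k)}k.$$
Then
$$\gamma_S(X_N)\le5\Big(\binom{n+k}k+1\Big)^2e^{-p/2}.$$
\end{prop}

Proposition \ref{gradient.prop} is proved in Appendix \ref{gradient.appendix}.

\begin{proof}[Proof of Proposition \ref{stage.prop}]
Start with $S=\Sigma$ and repeat the following round. Apply the test $(\gamma_S,p)$, and call the new family $\cN'$. Put $H=H(\cN')$, and let $\cD$ be an ellipsoid satisfying \eqref{pisier.eq}. In the Euclidean structure $|\cdot|_S$, let $E$ be the span of those principal semi-axes of $\cD$ that are longer than $h^{46}\sqrt n$. If $\dim E<n/h^2$, stop and set $\Sigma'=S$. Otherwise let $g$ have law $\gamma_S$, let $g_E$ be an independent standard Gaussian vector in $(E,|\cdot|_S)$, and replace $S$ by the covariance $\tilde S$ of
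\begin{equation}\label{update.eq}
v=(1-h^{-9})g+\xi,\qquad\xi:=h^{-2}g_E.
\end{equation}

Since $\tilde S\succeq(1-2h^{-9})S$, after $j\le17h^7$ replacements we have
\begin{equation}\label{S.lower}
S\succeq(1-34/h^2)\Sigma\succeq\Sigma/2\succeq\Sigma_0/4.
\end{equation}
We claim that after $j\le17h^7$ replacements, every norm $N$ in the current family satisfies
\begin{equation}\label{smallball.eq}
\gamma_S(B_N)\ge\exp(-n/h^8-jn/h^{16})\ge e^{-2n/h^8}.
\end{equation}
This holds for $j=0$. Assume that it holds at the start of a round that ends with a replacement. Take $N\in\cN'$ and set $t=h^{18}$.

By Markov's inequality, $|\xi|_S\le\sqrt{tn}$ with probability at least $1-1/t$. In that case $\xi\in h^{-37}\cD$ by the choice of $E$. According to \eqref{pisier.eq}, the set $h^{-37}\cD$ is covered by at most $e^{C_0n/t}$ translates of $h^{-19}H$. Anderson's inequality therefore gives
\begin{equation}\label{event.eq}
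q:=\PP(g\in B_N,\ \xi\in h^{-19}H)\ge\gamma_S(B_N)(1-1/t)e^{-C_0n/t}\ge e^{-3n/h^8}.
\end{equation}

Apply Proposition \ref{gradient.prop} to $\cN'$ with $k=\lceil n/h^9\rceil$. For this $k$,
$$\frac{6(n+k)}k\le12h^9\quad{\rm and}\quad\binom{n+k}k+1\le2(2eh^9)^k\le Qe^{n/h^8}.$$
The eigenvalues of $S^{-1}\tilde S$ are $(1-h^{-9})^2$ and $(1-h^{-9})^2+h^{-4}$. So \eqref{tilt.eq} applies with $s=h^{-4}$, and together with \eqref{cost.eq} and \eqref{event.eq} it yields
\begin{equation}\label{exception.eq}
\gamma_{\tilde S}(X_N)\le e^{n/(2h^8)}\sqrt5\,Qe^{n/h^8}e^{-p/4}\le Q^{-8}e^{-8n/h^8}\le q/t.
\end{equation}
Suppose that the event in \eqref{event.eq} occurs and that $v\notin X_N$. Then $|\xi|\le1$, and so $N(v)\le1+Q\le2Q$. By Euler's identity and the definition of $X_N$,
\begin{align*}
N(v)=\langle\nabla N(v),v\rangle&=(1-h^{-9})\langle\nabla N(v),g\rangle+\langle\nabla N(v),\xi\rangle\\
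&\le(1-h^{-9})N(g)+12h^9h^{-19}\le1.
\end{align*}
As $v$ has law $\gamma_{\tilde S}$, we conclude from \eqref{event.eq} and \eqref{exception.eq} that
$$\gamma_{\tilde S}(B_N)\ge(1-1/t)q\ge\gamma_S(B_N)(1-1/t)^2e^{-C_0n/t}\ge\gamma_S(B_N)e^{-n/h^{16}}.$$
This proves \eqref{smallball.eq} by induction.

Next we bound the number of rounds. In each replacement,
$$\frac12\log\frac{\det\tilde S}{\det S}\ge n\log(1-h^{-9})+\frac{\dim E}2\log(1+h^{-4})\ge\frac n{8h^6}.$$
On the other hand, \eqref{smallball.eq} and the type of $(\cN,\Sigma)$ give, for $N$ in the current family,
$$e^{-2n/h^8}(2\pi)^{n/2}(\det S)^{1/2}\le\vol(B_N)\le e^be^{hn}\vol(\cE_\Sigma)\le e^{b+hn}(2\pi e)^{n/2}(\det\Sigma)^{1/2}.$$
Thus $\frac12\log(\det S/\det\Sigma)\le2hn$ as long as $j\le17h^7$. Hence at most $16h^7$ replacements occur, and the procedure stops after at most $17h^7$ tests.

It remains to prove the covering estimate in the last round, in which $\dim E<n/h^2$. Projections and balls are now taken with respect to $|\cdot|_S$. By \eqref{pisier.eq}, the body $H$ is covered by at most $e^{C_0n/h^{18}}$ translates of $h^{18}\cD$. Each of them projects into a ball of radius $h^{64}\sqrt n$ in $E^\perp$. By the type of $(\cN,\Sigma)$ and \eqref{S.lower}, the body $H$ is also covered by at most $e^b$ translates of $2e^h\cE_S$. The projection of each of these onto $E$ is covered by at most $(1+4e^h)^{\dim E}$ balls of radius $\sqrt n$. Intersecting the two coverings, we obtain
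$$\log\cov(H,h^{65}\cE_S)\le\frac{C_0n}{h^{18}}+b+\frac n{h^2}\log(1+4e^h)\le b+\frac{2n}h.$$
Together with \eqref{S.lower} and \eqref{smallball.eq}, this proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rule.thm}]
Let $h_1$ be the least number of the form $2^ih_*$, $i=0,1,\ldots$, with $h_1\ge2\log Q$. Then $h_1\le\max(h_*,4\log Q)$. Since $Q\ge\max(n,Q_0)$, it follows that $h_1^{20}\le Q$.

The ellipsoid $Q^2\cE_{\Sigma_0}$ is the Euclidean unit ball, which contains $H(\cM)$. By Markov's inequality,
$$\gamma_{\Sigma_0}(B_N)\ge\gamma_{\Sigma_0}\{v:\ |v|\le1/Q\}\ge1-Q^{-2},\quad N\in\cM.$$
So $(\cM,\Sigma_0)$ has type $(n/h_1^8,0,e^{h_1})$.

Apply Proposition \ref{stage.prop} successively with $h=h_1,h_1/2,\ldots,h_*$. Its hypotheses persist. Indeed, $2n/h^8\le n/(h/2)^8$ and $h^{65}\le e^{h/2}$; the numbers $2n/h$ add up to at most $4n/h_*\le n$; and the product of the factors $1-34/h^2$ is at least $1/2$. These stages use at most $34h_1^7\le Q-1$ tests. Their total cost is at most
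$$\sum_h680\Big(\frac nh+h^7\log Q\Big)\le C\Big(\frac n{h_*}+h_1^8\Big)\le C\Big(\frac n{h_*}+\log^8Q\Big),$$
where we used $h_*^9\le Cn$.

Now write $h=h_*$. We have reached a pair $(\cN,\Sigma)$ of type $(2n/h^8,4n/h,h^{65})$. Choose $z_1,\ldots,z_m$, with $m\le e^{4n/h}$, such that the sets $z_i+h^{65}\cE_\Sigma$ cover $H(\cN)$. Let $g$ have law $\gamma_\Sigma$. The last test is $(\nu,p)$, where $\nu$ is the average of the laws of $z_i+h^{66}g$, $1\le i\le m$, and $p=10(n/h+\log Q)$.

Let $N$ and $\tilde N$ belong to a subfamily of $\cN$ that passes this test, and let $X$ be the exceptional set in \eqref{test.def}. Take $u\in B_N$. Then $|u-z_i|_\Sigma\le h^{65}\sqrt n$ for some $i$, and \eqref{shift.eq} gives
\begin{equation}\label{last.exception}
\PP(u+h^{66}g\in X)\le e^{n/(2h^2)}(m\,\nu(X))^{1/2}\le Q^{-5}e^{-2n/h}<\tfrac12e^{-2n/h^8}.
\end{equation}
By convexity, at least one of the two numbers $\tilde N(u\pm h^{66}g)$ is no smaller than $\tilde N(u)$. Since $g$ and $B_N$ are symmetric,
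$$\PP\big(g\in B_N,\ \tilde N(u+h^{66}g)\ge\tilde N(u)\big)\ge\tfrac12\gamma_\Sigma(B_N)\ge\tfrac12e^{-2n/h^8}.$$
In view of \eqref{last.exception}, this event contains a point $g$ with $u+h^{66}g\notin X$. For that point,
$$\tilde N(u)\le\tilde N(u+h^{66}g)\le2N(u+h^{66}g)\le2(1+h^{66})\le h^{67}.$$
As $u\in B_N$ was arbitrary, \eqref{equivalent.eq} follows.
\end{proof}

\appendix

\section{Gradients of norms that pass a test}\label{gradient.appendix}

In this appendix we prove Proposition \ref{gradient.prop}. We first treat one vector $x$ at a time. The passage to all $x$ uses the rank of Hadamard powers of a nearly diagonal matrix. This device is explained by Alon \cite{alon09}, and Lata{\l}a and Nayar \cite{ln20} used it to prove a closely related comparison of weak and strong moments of random vectors.

\begin{proof}[Proof of Proposition \ref{gradient.prop}]
Let $v$ have law $\gamma_S$. Put $Y=\nabla N(v)/2$ if $N$ is differentiable at $v$ and $N(v)\le2Q$, and put $Y=0$ otherwise. Set $W=\bigcup_{\tilde N\in\cN}B_{\tilde N}$. We first show that
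\begin{equation}\label{weak.eq}
\PP(|\langle Y,x\rangle|>1)\le\beta:=5e^{-p/2}\quad{\rm for\ every}\ x\in W.
\end{equation}
Let $x\in B_{\tilde N}$ and $\tau=Q^{-3}$. Then $|x|\le1$ and $|\tau x|_S\le2\sqrt nQ^2\tau\le1$. Let $X$ be the exceptional set in \eqref{test.def} for $N$ and $\tilde N$. By \eqref{shift.eq}, the probability that one of the three points $v$ and $v\pm\tau x$ lies in $X$ is at most $e^{-p}+4e^{-p/2}\le\beta$. Suppose that none of them does, and that $Y\ne0$. Then $N(v\pm\tau x)\le3Q$, and convexity gives
\begin{align*}
\pm\tau\langle\nabla N(v),x\rangle&\le N(v\pm\tau x)-N(v)\\
&\le\tilde N(v\pm\tau x)-\tilde N(v)+5Qe^{-p}\le\tau+5Qe^{-p}\le2\tau.
\end{align*}
This proves \eqref{weak.eq}.

Set $\Lambda=3(n+k)/k$ and $M=\binom{n+k}k+1$, so that $\Lambda^k>M-1$. A norm is differentiable almost everywhere, and a linear functional has the same supremum on $W$ as on $H(\cN)$. Hence
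$$q:=\gamma_S(X_N)=\PP\Big(\sup_{x\in W}\langle Y,x\rangle>\Lambda\Big).$$
Assume, contrary to the assertion, that $q>M^2\beta$. Let $Y_1,\ldots,Y_M$ be independent, each having the law of $Y$ conditioned on the last event. Since $W$ is star-shaped about the origin, there is a point $x_i\in W$, depending measurably on $Y_i$ alone, with $\langle Y_i,x_i\rangle=\Lambda$. One may take the first $x$ in a fixed dense sequence of $W$ with $\langle Y_i,x\rangle>\Lambda$ and scale it down.

By \eqref{weak.eq} and independence, $\PP(|\langle Y_j,x_i\rangle|>1)\le\beta/q<M^{-2}$ for $i\ne j$. So for some outcome we have $|\langle Y_j,x_i\rangle|\le1$ for all $i\ne j$. The matrix
$$\big(\langle Y_j,x_i\rangle^k\big)_{1\le i,j\le M}$$
is then strictly diagonally dominant, and it has rank $M$. But each of its columns consists of the values at $x_1,\ldots,x_M$ of a polynomial of degree at most $k$ in $n$ variables. These polynomials form a space of dimension $M-1$, which is a contradiction.
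\end{proof}

\section{Long submartingales of norms}\label{example.appendix}

In this appendix we show that the term $n\log(2/\epsilon)$ in Theorem \ref{submartingale.thm}(i) has the right order, and that the exponent $1/100$ in Theorem \ref{submartingale.thm}(ii) cannot be raised above $2$.

\begin{ex}{\rm
Let $n\ge2$ and $0<\theta<1$, and let $a_1,\ldots,a_{2L}$ be Euclidean unit vectors with $|\langle a_i,a_j\rangle|\le\theta$ for $i\ne j$. For $1\le r\le L$, define random weights as follows. The pair $(w_{2r-1}(t),w_{2r}(t))$ has both entries equal to $(1+\theta)/2$ when $t<r$. It equals $(1,\theta)$ or $(\theta,1)$, according to an independent fair coin, when $t=r$. It equals $(1,1)$ when $t>r$. Put
$$N_t(v)=\max\Big(|v|,\ \theta^{-1}\max_iw_i(t)|\langle a_i,v\rangle|\Big),\quad0\le t\le L.$$
Each weight satisfies $\EE_tw_i(t+1)\ge\max(w_i(t),w_i(0))$. By Jensen's inequality, $N_t$ is a submartingale of norms with $Q=\max(n,1/\theta)$, and \eqref{omega.eq} holds with $\omega=N_0$. However, every value of $N_t$ with $t\ge1$ has a weight $w_i(t)=\theta$, and for that index
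$$N_t(a_i)=1,\qquad\omega(a_i)=\frac{1+\theta}{2\theta}.$$

The set of unit vectors $b$ with $|\langle a,b\rangle|>\theta$ has normalized measure at most $(1-\theta^2)^{(n-1)/2}$ for each unit vector $a$. A maximal system as above therefore has at least $(1-\theta^2)^{-(n-1)/2}$ members. With $\theta=1/(1+4\epsilon)$, the conclusion of Theorem \ref{submartingale.thm}(i) thus fails for
$$L=\Big\lfloor\frac12\big(1-(1+4\epsilon)^{-2}\big)^{-(n-1)/2}\Big\rfloor\ge\Big\lfloor\frac12(8\epsilon)^{-(n-1)/2}\Big\rfloor.$$
With $\theta=1/(2\Gamma)$, the conclusion of Theorem \ref{submartingale.thm}(ii) fails for
$$L=\Big\lfloor\frac12\exp\Big(\frac{n-1}{8\Gamma^2}\Big)\Big\rfloor.$$
}\end{ex}

\end{document}
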